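# Subgroup lattices are stably universal: a disproof of Shareshian's wedge-of-spheres conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shareshian conjectured in 2003 that every open interval in the subgroup lattice of a finite group is homotopy equivalent to a wedge of spheres. We disprove this, even for the full subgroup lattice. For every nonempty finite complex $K$, we construct an interval homotopy equivalent to the wedge of $\Sigma K$ with spheres of arbitrarily high dimension. We also construct a finite group whose poset of proper nontrivial subgroups is homotopy equivalent to a nonempty wedge of copies of an iterated suspension of $K$. Finally, we show that arbitrary torsion occurs in the homology of coset posets and, at every prime, of Quillen complexes of solvable groups. The proofs do not use the classification of finite simple groups.

## 1. Introduction

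All groups, posets and simplicial complexes are finite. We identify a poset with its order complex, and homology has integer coefficients. A point counts as an empty wedge of spheres. We write:

- $(H,G)$ for the poset of subgroups strictly between $H$ and $G$;
- $\mathcal C(G)$ for the poset of cosets of proper subgroups of $G$;
- $\mathcal A_p(G)$ for the poset of nontrivial elementary abelian $p$-subgroups of $G$;
- $\mathcal A_{\ge k}(P)$ for the poset of elementary abelian subgroups of rank at least $k$ in a $p$-group $P$.

### Previous results

Bouc and Thévenaz [BT] proved that $\mathcal A_{\ge2}(P)$ is homotopy equivalent to a wedge of spheres, and Fumagalli and Shareshian [FS] counted the spheres for odd $p$. It is a long-standing question how far this behaviour extends among subgroup complexes.

*Intervals.* Kratzer and Thévenaz [KT] proved that intervals in solvable groups are wedges of spheres up to homotopy. Shareshian proposed that solvability is unnecessary.

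> **Conjecture** [Sh1]. For all finite groups $H<G$, the interval $(H,G)$ has the homotopy type of a wedge of spheres.

He proved that in a minimal counterexample either $G$ is almost simple, or $H$ complements a nonabelian minimal normal subgroup. The conjecture would give a topological reason why some finite lattices are not subgroup intervals, and so would settle the problem of Pálfy and Pudlák [PP]. A negative solution of that problem was recently announced in [O].

*Coset posets.* Brown [Br] proved that $\mathcal C(G)$ is a wedge of spheres up to homotopy when $G$ is solvable.

*Quillen complexes.* Pulkus and Welker [PW] reduced the wedge-of-spheres question for $\mathcal A_p(G)$, with $G$ solvable, to a question about upper intervals. An affirmative answer for odd $p$ was claimed in [Fu], although the recent account [Pi] still presents the matter as a question. Failures were known for nonsolvable groups: $\mathcal A_3(A_{13})$ has torsion [Sh2], and $\mathcal A_3(A_{10})$ has a non-free fundamental group [MP].

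The closest realization theorem that we know concerns racks. Saki and Faghihi [SF] obtain an iterated suspension of any complex as a homotopy retract of the proper part of a subrack lattice.

### New results

Throughout, $K$ is an arbitrary nonempty finite simplicial complex and $\Sigma$ denotes suspension.

**Theorem A.** *For every integer $d$ there are finite groups $H<G$ with*
$$(H,G)\simeq \Sigma K\vee(\text{a wedge of spheres of dimensions greater than }d).$$

Thus every finitely generated abelian group is $H_2$ of an interval, and the conjecture is false. With a second suspension the spheres can be removed.

**Theorem B.** *There is a group $G=N\rtimes H$, with $N$ a direct power of $A_5$ and $H$ solvable, such that $(H,G)$ is homotopy equivalent to a wedge of six copies of $\Sigma^2K$.*

**Theorem C.** *There are a finite group $G$ and integers $a,m\ge1$ with*
$$(1,G)\simeq\bigvee_{i=1}^{a}\Sigma^mK .$$
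*One can choose $G$ with a minimal normal subgroup $N$ that is a power of $A_5$, and with $G/N$ solvable.*

So the Kratzer–Thévenaz theorem fails as soon as one nonabelian chief factor is allowed. Taking $K=\mathbb{RP}^2$ gives a subgroup lattice that is rationally acyclic but not contractible. Taking $K=\mathbb{CP}^2$ gives one with free homology and a nonzero Steenrod square. Some suspension is necessary in Theorem C when $G$ is not simple, by (T4) below.

**Theorem D.** *There are a finite group $G$ and an integer $m$ such that $\widetilde H_j(K)$ is a direct summand of $\widetilde H_{j+m}(\mathcal C(G))$ for all $j$.*

**Theorem E.** *For every prime $p$ there are an integer $k\ge1$ and a $p$-group $P$ of class two with the following properties.*

1. *$K$ is a homotopy retract of $\mathcal A_{\ge k+1}(P)$. If $p=2$, the two are homotopy equivalent.*
2. *For every prime $r\ne p$, the space $\Sigma^kK$ is a homotopy retract of $\mathcal A_p(G)$, where $G$ is the solvable group $\mathbb F_r[P]\rtimes P$.*

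Part 1 shows that the theorem of Bouc and Thévenaz does not extend to arbitrary truncations. Part 2 answers the wedge-of-spheres question for solvable groups negatively at every prime. In particular, it contradicts the claim for odd $p$ mentioned above.

The idea behind Theorems A–D is to encode $K$ in the problem of extending a homomorphism from a subgroup to larger subgroups. A twisted wreath product then converts the poset of extensions into an interval.

## 2. Preliminaries

We write $*$ for the join and regard the empty space as $S^{-1}$. Thus $S^{j-1}*X=\Sigma^jX$. We use four known results.

**(T1)** [Q, §1] Order-preserving maps $f\le g$ are homotopic. In particular, if $f:\mathcal P\to\mathcal P$ is order-preserving and $f\ge\mathrm{id}$ or $f\le \mathrm{id}$, then $\mathcal P\simeq f(\mathcal P)$.

**(T2)** [Q, Proposition 1.6] An order-preserving map $f:\mathcal P\to\mathcal Q$ is a homotopy equivalence if every $f^{-1}(\mathcal Q_{\le y})$ is contractible.

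**(T3)** [BWW, Theorem 2.5] Let $f:\mathcal P\to\mathcal Q$ be order-preserving, with $\mathcal Q$ connected and every $f^{-1}(\mathcal Q_{\ge y})$ nonempty. Suppose that the inclusion $f^{-1}(\mathcal Q_{>y})\subseteq f^{-1}(\mathcal Q_{\ge y})$ is null-homotopic for every non-maximal $y$. Then
$$\mathcal P\simeq\mathcal Q\vee\bigvee_{y\in\mathcal Q}\bigl(f^{-1}(\mathcal Q_{\ge y})*\mathcal Q_{<y}\bigr).$$
The same holds with all orders reversed.

**(T4)** [BW], [KT] If $N$ is a proper nontrivial normal subgroup of $G$, then
$$(1,G)\simeq\bigvee_C\Sigma\bigl((1,C)*(C,G)\bigr),$$
where $C$ runs over the complements to $N$ in $G$.

We also use the following standard form of Scott's lemma.

**(S)** If $T$ is nonabelian simple and $f_1,\dots,f_s:U\to T$ are epimorphisms with distinct kernels, then $(f_1,\dots,f_s):U\to T^s$ is onto.

The theorems depend only on the homotopy type of $K$. After a barycentric subdivision, or after replacing a point by a path with two edges, we may assume that **$K$ is a flag complex on $[n]=\{1,\dots,n\}$ and is not a simplex**. We count $\varnothing$ as a face. Let $\Lambda$ be the nonempty set of pairs $(i,j)$, $i<j$, that are not edges. A subset of $[n]$ is a face exactly when it contains no pair from $\Lambda$.

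For a finite field $\mathbb F$, let $\mathcal S(\mathbb F)$ be the poset of nonzero subspaces $L\le\mathbb F^n$ such that $v_iv_j=0$ for all $v\in L$ and $(i,j)\in\Lambda$. The *support* of $L$ is the set of coordinates that do not vanish identically on $L$. A similar encoding by supports appears in [SF].

**Lemma 2.1.** *A nonzero subspace lies in $\mathcal S(\mathbb F)$ if and only if its support is a face of $K$. Moreover, $\mathcal S(\mathbb F)\simeq K$.*

*Proof.* A vector space is not the union of two proper subspaces. So $v_iv_j$ vanishes on $L$ exactly when one of the two coordinates does. This proves the first statement. Now apply (T1) to $L\mapsto\mathbb F^{\operatorname{supp}L}$, whose image is the poset of nonempty faces of $K$. ∎

## 3. A join formula for twisted wreath products

Fix a nonabelian simple group $T$, groups $A\le H$, and a homomorphism $\varphi:A\to\operatorname{Aut}T$.

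An *extension* is a pair $e=(B,\psi)$, where $A\le B\le H$ and $\psi:B\to\operatorname{Aut}T$ is a homomorphism with $\psi|_A=\varphi$. We put $(B,\psi)\le(B',\psi')$ if $B\le B'$ and $\psi'|_B=\psi$. The least extension is $e_0=(A,\varphi)$. Let $\mathcal E$ be the poset of extensions other than $e_0$.

For $e=(B,\psi)$, let $\mathcal F(e)$ be the poset of $\psi(B)$-invariant subgroups $S$ with $1<S<T$. For $S\in\mathcal F(e)\cup\{T\}$, put
$$N(e,S)=\{f:H\to S\mid f(bh)=\psi(b)(f(h))\text{ for all }b\in B,\ h\in H\}.$$
Under pointwise multiplication this group is isomorphic to $S^{|H:B|}$.

Let $N=N(e_0,T)$, and let $H$ act on $N$ by $(hf)(x)=f(xh)$. The *twisted wreath product* of $(H,A,\varphi)$ is $G=N\rtimes H$. The group $H$ permutes the simple factors of $N$ transitively, so $N$ is a minimal normal subgroup of $G$.

The map $U\mapsto UH$ identifies the poset $\mathcal U$ of proper nontrivial $H$-invariant subgroups of $N$ with $(H,G)$. The subgroups $N(e,S)\ne N$ lie in $\mathcal U$, and we call them *standard*.

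If $U\le N$ is $H$-invariant, then all the evaluation maps $\mathrm{ev}_x:U\to T$, $x\in H$, have the same image $S(U)$. We call $U$ *full* if $S(U)=T$. The next lemma is known (see [BL], [As]), and we include its short proof.

**Lemma 3.1.** *The map $e\mapsto N(e,T)$ is an anti-isomorphism from the poset of all extensions to the poset of full $H$-invariant subgroups of $N$.*

*Proof.* Let $U$ be full, and put $B=\{b\in H:\ker\mathrm{ev}_b=\ker\mathrm{ev}_1\}$, with kernels taken in $U$. For $b\in B$ there is a unique $\psi(b)\in\operatorname{Aut}T$ with $f(b)=\psi(b)(f(1))$ for all $f\in U$. Replacing $f$ by $hf$ gives $f(bh)=\psi(b)(f(h))$. It follows that $B$ is a subgroup, that $e=(B,\psi)$ is an extension, and that $U\le N(e,T)$.

If $\ker\mathrm{ev}_x=\ker\mathrm{ev}_y$, then replacing $f$ by $y^{-1}f$ shows that $xy^{-1}\in B$. So evaluations at representatives of distinct cosets $Bx$ have distinct kernels. By (S), $U=N(e,T)$.

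Clearly $e\le e'$ implies $N(e',T)\le N(e,T)$. Conversely, suppose this inclusion holds, with $e'=(B',\psi')$, and let $b\in B$. Then $f(b)=\psi(b)(f(1))$ for all $f\in N(e',T)$. The values of such $f$ on different cosets of $B'$ are independent. Hence $b\in B'$ and $\psi'(b)=\psi(b)$. ∎

**Proposition 3.2.** *Suppose that the inclusion $\mathcal F(e)\subseteq\mathcal F(e_0)$ is a homotopy equivalence for every extension $e$. Then*
$$(H,G)\simeq\mathcal F(e_0)*\mathcal E .$$
*Moreover, the inclusion of the poset of standard subgroups in $\mathcal U$ is a homotopy equivalence.*

*Proof.* Form a poset $\mathcal Q$ by placing all of $\mathcal F(e_0)$ below all of $\mathcal E^{\mathrm{op}}$. Its order complex is $\mathcal F(e_0)*\mathcal E$. Define $\theta:\mathcal U\to\mathcal Q$ by $\theta(U)=S(U)$ if $U$ is not full, and $\theta(N(e,T))=e$. By Lemma 3.1, $\theta$ is well defined and order-preserving.

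Let $\mathcal X\subseteq\mathcal U$ be any subposet containing the standard subgroups. It suffices to show that $\theta|_{\mathcal X}$ is a homotopy equivalence.

Let $\mathcal X_0$ consist of the members of $\mathcal X$ that are not full. For an extension $e$, let $\mathcal X_0(e)$ consist of the members of $\mathcal X_0$ contained in $N(e,T)$. The rule $U\mapsto S(U)$ maps $\mathcal X_0(e)$ to $\mathcal F(e)$, and the preimage of $\mathcal F(e)_{\le S}$ has greatest element $N(e,S)$. By (T2), this map is a homotopy equivalence. Since $\mathcal X_0=\mathcal X_0(e_0)$, the hypothesis now shows that the inclusion $\mathcal X_0(e)\subseteq\mathcal X_0$ is a homotopy equivalence. So $\mathcal X_0(e)$ is a strong deformation retract of $\mathcal X_0$.

We check (T2) for $\theta|_{\mathcal X}$. For $S\in\mathcal F(e_0)$, the preimage of $\mathcal Q_{\le S}$ has greatest element $N(e_0,S)$. For $e\in\mathcal E$, the preimage of $\mathcal Q_{\le e}$ is
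$$\mathcal X_0\cup\mathcal X_{\le N(e,T)}.$$
Both pieces are downward closed, so every chain in the union lies in one of them. Their intersection is $\mathcal X_0(e)$. The union therefore deformation retracts to the cone $\mathcal X_{\le N(e,T)}$, and is contractible. ∎

## 4. Proof of Theorem A

### A permutation group

Fix a prime $q\ge3$. Let $Y$ be the $\mathbb F_q$-space with basis $\{\varepsilon_\tau:\tau\in K\}$. For $\sigma\subseteq[n]$ put
$$Y_\sigma=\langle\varepsilon_\tau:\sigma\not\subseteq\tau\rangle ,\qquad Y_i=Y_{\{i\}}.$$
The following properties are immediate.

- Each $Y_i$ is nonzero, and $Y_\sigma=\sum_{i\in\sigma}Y_i$.
- The codimension of $Y_\sigma$ is the number $c(\sigma)$ of faces containing $\sigma$. In particular, $Y_\sigma=Y$ exactly when $\sigma\notin K$.
- If $\sigma\in K$ and $\sigma\subsetneq\sigma'$, then $Y_\sigma\subsetneq Y_{\sigma'}$.

Let $V=\bigoplus_iY_i$ be the external direct sum, and put
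$$D=\prod_i\mathrm{GL}(Y_i),\qquad \Gamma=V\rtimes D.$$
The summands $Y_i$ are pairwise non-isomorphic irreducible $D$-modules. So the subgroups of $\Gamma$ containing $D$ are exactly
$$\Gamma_\sigma=\Bigl(\bigoplus_{i\in\sigma}Y_i\Bigr)\rtimes D\qquad(\sigma\subseteq[n]).$$

The sum map $s:V\to Y$ is onto, because $[n]\notin K$. Let $\Omega$ be the set of left cosets of $\ker s$ in $\Gamma$. We identify $\Omega$ with $D\times Y$ by sending the coset of $gv$, for $g\in D$ and $v\in V$, to $(g,s(v))$. Then $D$ acts by left multiplication on the first coordinate, and $u\in V$ acts by
$$(g,y)\mapsto\bigl(g,\;y+s(g^{-1}\cdot u)\bigr).$$
Hence the $\Gamma_\sigma$-invariant subsets of $\Omega$ are the sets $D\times J$, where $J$ is a union of cosets of $Y_\sigma$.

### The extension poset

Let $T$ be any nonabelian simple group, and let $T_0\le T^\Omega$ be the group of constant functions. Put
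$$H=T^\Omega\rtimes\Gamma,\qquad A=T_0\times D .$$
Let $\varphi$ be trivial on $D$ and send the constant function $t$ to conjugation by $t$. Let $G$ be the twisted wreath product of $(H,A,\varphi)$. Since $\varphi(A)=\operatorname{Inn}T$, every $\mathcal F(e)$ is empty. So $(H,G)\simeq\mathcal E$ by Proposition 3.2.

For a partition $\pi$ of $\Omega$, let $T^\pi$ be the group of functions constant on its blocks. Let $(B,\psi)$ be an extension. If two coordinate projections of $B\cap T^\Omega$ have the same kernel, they differ by an automorphism of $T$. This automorphism is trivial, as the projections agree on $T_0$. By (S), $B\cap T^\Omega=T^\pi$ for some $\pi$.

Suppose that $f\gamma\in B$, with $f\in T^\Omega$ and $\gamma\in\Gamma$. This element permutes the simple factors of $T^\pi$, and hence their supports. So $\gamma$ preserves $\pi$, and $f$ normalizes $T^\pi$. Then $fT_0f^{-1}\le T^\pi$, and $Z(T)=1$ forces $f\in T^\pi$. Thus $\gamma\in B$. We conclude that $B=T^\pi\Gamma_\sigma$ for some $\sigma$, and that $\Gamma_\sigma$ preserves $\pi$.

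The group $\psi(T^\pi)$ is a direct power of $T$. It contains $\operatorname{Inn}T$ as a normal subgroup with trivial centralizer, so it equals $\operatorname{Inn}T$. Thus $\psi|_{T^\pi}$ factors through evaluation on a single block $b$. Since $\psi$ extends $\varphi$, it sends $f$ to conjugation by the value of $f$ on $b$. Also, $\Gamma_\sigma$ centralizes $T_0$, so $\psi(\Gamma_\sigma)=1$. It follows that $\Gamma_\sigma$ stabilizes $b$.

Conversely, every triple $(\pi,b,\sigma)$ such that $\Gamma_\sigma$ preserves $\pi$ and its block $b$ defines an extension in this way. The order is
$$(\pi,b,\sigma)\le(\pi',b',\sigma')\iff \pi'\text{ refines }\pi,\quad b'\subseteq b,\quad\sigma\subseteq\sigma'.$$

Splitting every block other than $b$ into singletons is an order-preserving map $\ge\mathrm{id}$. Write $\Omega\setminus b=D\times J$. By (T1), $\mathcal E$ is homotopy equivalent to
$$\mathcal P=\{(J,\sigma):\sigma\subseteq[n],\ J\subsetneq Y,\ J+Y_\sigma=J\}\setminus\{(\varnothing,\varnothing)\},$$
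ordered by inclusion in both coordinates.

### The homotopy type

Let $\mathcal Q$ be the poset of nonempty faces of the union of the full simplex on $[n]$ and the cone over $K$ with a new apex $0$. These two contractible complexes meet in $K$, so $\mathcal Q\simeq\Sigma K$.

If $(J,\sigma)\in\mathcal P$ and $J\neq\varnothing$, then $Y_\sigma\ne Y$, so $\sigma\in K$. We therefore have an order-preserving map
$$f:\mathcal P\to\mathcal Q,\qquad f(J,\sigma)=\begin{cases}\sigma&\text{if }J=\varnothing,\\ \{0\}\cup\sigma&\text{if }J\ne\varnothing.\end{cases}$$

We verify the hypotheses of (T3). If $y=\sigma\subseteq[n]$, then $f^{-1}(\mathcal Q_{\ge y})$ has least element $(\varnothing,\sigma)$, so it is contractible.

If $y=\{0\}\cup\sigma$, then
$$f^{-1}(\mathcal Q_{\ge y})=\{(J,\tau)\in\mathcal P:J\ne\varnothing,\ \tau\supseteq\sigma\}.$$
The map $(J,\tau)\mapsto(J,\sigma)$ is homotopic to the identity of this fibre. Its image is the poset of proper nonempty subsets of $Y/Y_\sigma$, which is a sphere of dimension $q^{c(\sigma)}-2$.

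On $f^{-1}(\mathcal Q_{>y})$ we have $\tau\supsetneq\sigma$, so $J$ contains at least two cosets of $Y_\sigma$. The image of this subposet therefore misses a point of the sphere. Hence its inclusion in the fibre is null-homotopic. Finally, $\mathcal Q_{<y}$ is a sphere of dimension $|\sigma|-1$.

Now (T3) gives
$$(H,G)\simeq\Sigma K\vee\bigvee_{\sigma\in K}S^{\,q^{c(\sigma)}+|\sigma|-2}.$$
Since $c(\sigma)\ge1$, any prime $q>d+2$ proves Theorem A. ∎

## 5. Proof of Theorem B

In Sections 5–7 we take $T=A_5$, identify $\operatorname{Aut}T$ with $S_5$, and put $t=(1\,2)$.

**Lemma 5.1.** *The poset $\mathcal F$ of proper nontrivial $t$-invariant subgroups of $A_5$ is homotopy equivalent to a wedge of six circles.*

*Proof.* The map $S\mapsto S\langle t\rangle$ identifies $\mathcal F$ with $(\langle t\rangle,S_5)$. For $W$ in this interval, let $W^\circ$ be the Young subgroup generated by the transpositions in $W$.

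If $W^\circ=\langle t\rangle$, then $W\le C_{S_5}(t)=S_2\times S_3$, and so $W$ equals $W_*=\langle t,(3\,4\,5)\rangle$. If $W_*<W<S_5$, then the orbit partition of $W^\circ$ is invariant under $(3\,4\,5)$, so it must be $12|345$. In that case $W=S_2\times S_3$. Thus $W_*$ lies below exactly one element, and we may delete it by (T1).

On the remaining poset, $W\mapsto W^\circ$ is order-preserving and $\le\mathrm{id}$. Its image is the proper part of the partition lattice of a four-element set. This is a connected graph with 13 vertices and 18 edges. ∎

**Proposition 5.2.** *There are a solvable group $H$, a subgroup $A$, and a homomorphism $\varphi:A\to S_5$ such that $\mathcal E\cong\mathcal S(\mathbb F_4)$ and every extension, including $e_0$, has image $\langle t\rangle$.*

*Proof.* Let $Q$ be any cyclic $2$-group with $|Q|\ge2|\Lambda|$. Put $M=\mathbb F_2[Q]$ and $z=\sum_{x\in Q}x$. Every nonzero $Q$-submodule of $M$ contains a nonzero fixed vector, and therefore contains $z$. Choose an injective additive map $\iota:\mathbb F_4^\Lambda\to M$.

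Let $V$ be the additive group of functions $Q\to\mathbb F_4^n$. Define a biadditive map $\beta:V\times V\to M$ by
$$\beta(v,w)=\sum_{x\in Q}x\cdot\iota\Bigl(\bigl(v(x)_i\,w(x)_j^{\,2}\bigr)_{(i,j)\in\Lambda}\Bigr).$$
Let $P$ be the $2$-group on the set $V\times M$ with multiplication
$$(v,c)(w,c')=(v+w,\ c+c'+\beta(v,w)).$$
We identify $M$ with the central subgroup $0\times M$.

Let $D=(\mathbb F_4^\times)^Q\rtimes Q$. The base group $(\mathbb F_4^\times)^Q$ acts on $V$ by pointwise scalar multiplication and acts trivially on $M$. The group $Q$ acts on both $V$ and $M$ by left translation. Since $\lambda^3=1$ for $\lambda\in\mathbb F_4^\times$, the map $\beta$ is $D$-equivariant. So $D$ acts on $P$ by automorphisms. Put
$$H=P\rtimes D,\qquad A=\langle z\rangle\times D,\qquad\varphi(z)=t,\qquad\varphi(D)=1 .$$
The group $H$ is solvable, and $z$ is central in it.

For $L\in\mathcal S(\mathbb F_4)\cup\{0\}$, Lemma 2.1 shows that $\beta$ vanishes on $L^Q\times L^Q$. So $U_L=L^Q\times0$ is a $D$-invariant subgroup of $P$. It satisfies $U_L=[U_L,D]$.

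*Claim. Every $D$-invariant subgroup $U\le P$ with $z\notin U$ is one of the $U_L$.*

The submodule $U\cap M$ does not contain $z$, so it is zero. Hence $U=\{(v,g(v)):v\in V'\}$ for a $D$-invariant subgroup $V'\le V$ and an equivariant function $g:V'\to M$.

Let $\omega$ generate $\mathbb F_4^\times$, and let $d_x\in D$ multiply by $\omega$ at $x$ and by $1$ elsewhere. Applying the operators $d_x-1$ and $d_x$ shows that $V'$ is a direct sum of $\mathbb F_4$-subspaces, one supported at each $x\in Q$. Invariance under $Q$ then gives $V'=L^Q$ for some $L\le\mathbb F_4^n$.

The square of $(v,g(v))$ is $(0,\beta(v,v))$, which lies in $U\cap M=0$. Taking $v$ supported at one point shows that $L\in\mathcal S(\mathbb F_4)\cup\{0\}$. Then $\beta$ vanishes on $V'\times V'$, so $g$ is additive. Equivariance gives $g(\omega v)=g(v)$, so $g$ vanishes on $(\omega-1)V'=V'$. This proves the claim.

Now let $(B,\psi)$ be an extension. Since $z$ is central, $\psi(B)\le C_{S_5}(t)=\langle t\rangle\times S_3$. Let $\chi:B\to\langle t\rangle$ be the first component of $\psi$. The subgroup $P\cap\ker\chi$ is $D$-invariant, has index two in $P\cap B$, and does not contain $z$. By the claim it equals some $U_L$. Therefore
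$$B=\langle z\rangle\times U_LD. \tag{1}$$
Since $D\le\ker\psi$, we also have $U_L=[U_L,D]\le\ker\psi$. So $\psi$ is the projection onto $\langle z\rangle\cong\langle t\rangle$.

Conversely, each $L$ defines an extension in this way, and $L=0$ gives $e_0$. The order on these extensions is inclusion of the subspaces $L$. ∎

Let $G$ be the twisted wreath product of these data. Every $\mathcal F(e)$ equals $\mathcal F$. By Proposition 3.2 and Lemmas 2.1 and 5.1,
$$(H,G)\simeq\mathcal F*\mathcal E\simeq\Bigl(\bigvee_{i=1}^6S^1\Bigr)*K\simeq\bigvee_{i=1}^6\Sigma^2K .$$
This proves Theorem B. ∎

## 6. Proof of Theorem C

To use (T4), we need a complement whose own subgroup lattice is not contractible. We will enlarge $H$ to achieve this without changing the extension poset.

Let $\mathfrak C$ be the smallest class of groups that contains the trivial group and is closed under $R\mapsto W\rtimes R$, where $W$ is an irreducible $\mathbb F_pR$-module for some prime $p$. Its members are solvable.

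For distinct primes $p$ and $r$, let $\zeta$ be a primitive $r$-th root of unity over $\mathbb F_p$. Put $\Phi(p,r)=W\rtimes\langle\zeta\rangle$, where $W$ is the additive group of $\mathbb F_p(\zeta)$ and $\zeta$ acts by multiplication.

**Lemma 6.1.**

1. *If $1\ne R\in\mathfrak C$, then $(1,R)$ is homotopy equivalent to a wedge of a positive number of spheres of one dimension $\ge-1$.*
2. *If $R\in\mathfrak C$ acts transitively on $X$ and $r\nmid p|R|$, then $\Phi(p,r)\wr_XR\in\mathfrak C$.*
3. *Every solvable group embeds in a member of $\mathfrak C$.*

*Proof.* Part 1 is a case of [KT]. Write $R=W\rtimes R'$ as in the definition. If $R'=1$, then $(1,R)$ is empty. Otherwise the complements to $W$ are maximal subgroups isomorphic to $R'$, and we apply (T4) and induction.

For part 2, Maschke's theorem shows that $\langle\zeta\rangle^X$ is a direct sum of irreducible $\mathbb F_rR$-modules. Adjoining them one at a time gives $\langle\zeta\rangle\wr_XR\in\mathfrak C$. The coordinates of $W^X$ are pairwise non-isomorphic irreducible $\langle\zeta\rangle^X$-modules, and $R$ permutes them transitively. So $W^X$ is irreducible for $\langle\zeta\rangle\wr_XR$.

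For part 3, let $E$ be a minimal normal subgroup of a nontrivial solvable group $H$. It is an elementary abelian $p$-group. By induction, $H/E$ embeds in some $R\in\mathfrak C$. Choose a prime $r>|E|\,|R|$. Then $|W|>r>|E|$, so $E$ embeds in $\Phi(p,r)$. By the Kaloujnine–Krasner theorem, $H$ embeds in the regular wreath product $E\wr(H/E)$. Hence it embeds in $\Phi(p,r)\wr R$, which lies in $\mathfrak C$ by part 2. ∎

**Lemma 6.2.** *In Proposition 5.2 one can take $H\in\mathfrak C$.*

*Proof.* Start with $(H,A,\varphi)$ as in that proposition, and embed $H$ in some $R\in\mathfrak C$. Let $X=R/H$, with base point $x_0=H$. Choose an odd prime $r\nmid|R|$. Write $\Phi=\Phi(2,r)=W\rtimes\langle\zeta\rangle$, and put
$$H^*=\Phi\wr_XR\in\mathfrak C.$$

Let $W_0$ be the copy of $W$ at $x_0$, and let $\Phi_1$ be the product of the copies of $\Phi$ at all other points. Fix an epimorphism $\lambda:W_0\to\langle t\rangle$. For $B\le H$ and a homomorphism $\psi:B\to\langle t\rangle$, define
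$$B^+=W_0\times(\Phi_1\rtimes B),\qquad\psi^+(wfb)=\lambda(w)\psi(b)\quad(w\in W_0,\ f\in\Phi_1,\ b\in B).$$
If $(B,\psi)$ is an extension of $(A,\varphi)$, then $(B^+,\psi^+)$ is an extension of $(A^+,\varphi^+)$ in $H^*$. We show that there are no others.

Let $(B',\psi')$ be an extension of $(A^+,\varphi^+)$. The subgroup $W^X\le A^+$ is normal in $H^*$ and has image $\langle t\rangle$. So $t$ is central in $\psi'(B')$, and $B'$ fixes the homomorphism $\varphi^+|_{W^X}$ under conjugation.

This homomorphism is $\lambda$ composed with projection to the coordinate $x_0$. An element that fixes it must fix $x_0$. No nontrivial power of $\zeta$ fixes $\lambda$, because $(\zeta^i-1)W=W$ when $\zeta^i\neq1$. The stabilizer is therefore $H^+$.

Thus $A^+\le B'\le H^+$, and so $B'=B^+$ for some $A\le B\le H$. The restriction $\psi=\psi'|_B$ extends $\varphi$, so it has image $\langle t\rangle$, and $\psi'=\psi^+$. Hence $(H^*,A^+,\varphi^+)$ has the required properties. ∎

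*Proof of Theorem C.* Take $(H,A,\varphi)$ as in Lemma 6.2, and let $G=N\rtimes H$ be its twisted wreath product. We determine $(C,G)$ for every complement $C$ to $N$.

The group $NA$ normalizes the kernel of $\mathrm{ev}_1:N\to T$. Its conjugation action on the quotient gives a homomorphism $\rho:NA\to S_5$ with $\rho(N)=A_5$ and $\rho|_A=\varphi$. Put $A_C=C\cap NA$ and $\varphi_C=\rho|_{A_C}$. The map
$$f\longmapsto\bigl(c\mapsto\mathrm{ev}_1(cfc^{-1})\bigr)$$
is a $C$-equivariant homomorphism from $N$ to the base group of the twisted wreath product of $(C,A_C,\varphi_C)$. It is injective because $C$ is transitive on the simple factors of $N$. It is then bijective because $|C:A_C|=|H:A|$.

So $(C,G)$ is the interval attached to $(C,A_C,\varphi_C)$ in Section 3. Identify $C$ with $H$ through $G/N$. Then $A_C=A$ and $\operatorname{sgn}\circ\varphi_C=\operatorname{sgn}\circ\varphi$.

*Case 1: $\varphi_C(A)\cap A_5=1$.* Then $\varphi_C(A)$ is generated by an odd involution, that is, by a transposition. Since $\varphi_C$ and $\varphi$ have the same sign, they are conjugate in $S_5$. Conjugation identifies their extension posets, and Proposition 3.2 gives $(C,G)\simeq\bigvee_{i=1}^6\Sigma^2K$. This case includes $C=H$.

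*Case 2: $\varphi_C(A)\cap A_5\ne1$.* Let $e=(B,\psi)$ be any extension of $\varphi_C$, and put $S_0=\psi(B)\cap A_5$. This group is nontrivial, solvable and $\psi(B)$-invariant, so $S_0\in\mathcal F(e)$. For $S\in\mathcal F(e)$, the product $SS_0$ is an invariant subgroup that normalizes $S$. It is proper because $A_5$ is simple. The maps $S\le SS_0\ge S_0$ now show, by (T1), that $\mathcal F(e)$ is contractible. This holds for every $e$, including the least one. So $(C,G)$ is contractible by Proposition 3.2.

By Lemma 6.1, $(1,C)\cong(1,H)$ is a wedge of a positive number of spheres of some dimension $\ell$. Now (T4) shows that $(1,G)$ is homotopy equivalent to a wedge of a positive number of copies of $\Sigma^{\ell+4}K$. ∎

## 7. Proof of Theorem D

For $N\trianglelefteq G$, let $\mathcal C(G,N)$ be the poset of cosets $gS$ with $S<G$ and $SN=G$. We use two results of Brown [Br, Propositions 10 and 11]:

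- $\mathcal C(G)\simeq\mathcal C(G/N)*\mathcal C(G,N)$.
- The coset poset of a nontrivial solvable group is homotopy equivalent to a wedge of a positive number of spheres of one dimension.

Take $G=N\rtimes H$ from Section 5, and write $\mathcal I=(H,G)$. By Brown's results and Theorem B, it suffices to show that $\widetilde H_j(\mathcal I)$ is a direct summand of $\widetilde H_{j+1}(\mathcal C(G,N))$ for all $j$. We do this when $Q$ is large. As in [DR], we obtain cycles from a linear system with more unknowns than equations.

Let $\mathcal I'\subseteq\mathcal I$ consist of the subgroups $UH$ with $U$ standard. This inclusion is a homotopy equivalence by Proposition 3.2. We have
$$|\mathcal I'|\le(|\mathcal F|+1)(|\mathcal S(\mathbb F_4)|+1),$$
a bound independent of $Q$. On the other hand, (1) gives $|H:B|\ge|M|/2$ for every extension. So every standard subgroup has order at least $2^{|M|/2}$. For large $Q$ it follows that
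$$\sum_{S\in\mathcal I'}|G:S|<|G:H| .$$

The natural map $\mathbb Z[G/H]\to\bigoplus_{S\in\mathcal I'}\mathbb Z[G/S]$ therefore has a nonzero kernel. Choose an element $\sum_{g\in N}a_g\,gH$ of the kernel whose coefficients have greatest common divisor $1$. Choose integers $b_g$ with $\sum_g a_gb_g=1$.

On augmented chain complexes, define $\alpha:C_j(\mathcal I')\to C_{j+1}(\mathcal C(G,N))$ by
$$\alpha(S_0<\dots<S_j)=\sum_{g\in N}a_g\,(gH\subset gS_0\subset\dots\subset gS_j).$$
The chain $(gS_0\subset\dots\subset gS_j)$ depends only on the coset $gS_0$. So the boundary terms that omit $gH$ sum to zero, by the choice of the $a_g$. For $j=-1$ we use $\sum_g a_g=0$, which holds because $\mathcal I'\ne\varnothing$. Thus $\partial\alpha=-\alpha\partial$.

Define $\gamma:C_{j+1}(\mathcal C(G,N))\to C_j(\mathcal I)$ by
$$\gamma(gH\subset gS_0\subset\dots\subset gS_j)=b_g\,(S_0<\dots<S_j)\qquad(g\in N),$$
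and let $\gamma$ vanish on chains that do not begin with a left coset of $H$. The cosets of $H$ are minimal in $\mathcal C(G,N)$, since no proper subgroup of $H$ supplements $N$. Hence $\gamma\partial=-\partial\gamma$.

The composite $\gamma\alpha$ is the inclusion $C_*(\mathcal I')\to C_*(\mathcal I)$, which induces an isomorphism on homology. So $\alpha$ is split injective on homology, as required. ∎

## 8. Proof of Theorem E

Let $k=|\Lambda|$. Let $P$ be the group on the set $\mathbb F_p^n\times\mathbb F_p^\Lambda$ with multiplication
$$(v,c)(w,c')=\bigl(v+w,\ c+c'+(v_iw_j)_{(i,j)\in\Lambda}\bigr).$$
The subgroup $Z=0\times\mathbb F_p^\Lambda$ is central of rank $k$, and
$$[(v,c),(w,c')]=\bigl(0,(v_iw_j-w_iv_j)_{(i,j)}\bigr),\qquad(v,c)^p=\Bigl(0,\tbinom p2(v_iv_j)_{(i,j)}\Bigr).$$
As in [BT] and [FS], applying (T1) to $E\mapsto EZ$ gives
$$\mathcal A_{\ge k+1}(P)\simeq\mathcal A_p(P)_{>Z}.$$
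We identify $E\in\mathcal A_p(P)_{>Z}$ with the subspace $E/Z\le\mathbb F_p^n$.

If $p=2$, the formula for squares shows that $\mathcal A_2(P)_{>Z}=\mathcal S(\mathbb F_2)$. This is homotopy equivalent to $K$ by Lemma 2.1.

If $p$ is odd, then $P$ has exponent $p$. So $\mathcal A_p(P)_{>Z}$ consists of the nonzero subspaces $L$ such that $v_iw_j=w_iv_j$ for all $v,w\in L$ and $(i,j)\in\Lambda$. For such an $L$, put
$$\operatorname{lead}(L)=\bigl\{\min\{i:v_i\ne0\}:0\ne v\in L\bigr\}.$$
Suppose that $i<j$ lie in this set, witnessed by $v$ and $w$ respectively. Then $w_i=0$, so
$$v_iw_j-w_iv_j=v_iw_j\ne0.$$
Hence $(i,j)\notin\Lambda$, and $\operatorname{lead}(L)$ is a nonempty face of $K$.

The map $\operatorname{lead}$ is order-preserving, and $\sigma\mapsto\mathbb F_p^\sigma$ is an order-preserving right inverse. So $K$ is a retract of $\mathcal A_p(P)_{>Z}$. This proves part 1.

For part 2, put $W=\mathbb F_r[P]$ and $G=W\rtimes P$. Let $E\in\mathcal A_p(P)$ have rank $s$. It acts faithfully on the abelian $p'$-group $W$. By [Q, Theorem 11.2], $\mathcal A_p(WE)$ is then homotopy equivalent to a wedge of a positive number of $(s-1)$-spheres.

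The projection $f:\mathcal A_p(G)\to\mathcal A_p(P)$ satisfies $f^{-1}(\mathcal A_p(P)_{\le E})=\mathcal A_p(WE)$. For $s\ge2$, the subposet $f^{-1}(\mathcal A_p(P)_{<E})$ has dimension $s-2$, so its inclusion in this fibre is null-homotopic. Also, $\mathcal A_p(P)$ is contractible, by the maps $E\le EZ\ge Z$. Thus (T3) yields the Pulkus–Welker decomposition [PW]
$$\mathcal A_p(G)\simeq\bigvee_{E\in\mathcal A_p(P)}\bigl(\mathcal A_p(WE)*\mathcal A_p(P)_{>E}\bigr).$$
The summand for $E=Z$ has $S^{k-1}*K=\Sigma^kK$ as a homotopy retract. ∎

**A remaining question.** When $K$ is connected, the intervals in Theorems A–C are simply connected. We do not decide whether an interval can have a non-free fundamental group or a nonzero cup product of positive-degree classes.
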